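# Bourgain's theorems for noncommutative $H^\infty$, via a corona theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\subset M$ be a semifinite subdiagonal algebra, a maximal subdiagonal algebra of a σ-finite von Neumann algebra, or a nest algebra. We prove that every operator from $A$ into a Banach space of finite cotype extends to $M$. We prove the noncommutative and operator space Grothendieck inequalities for $A$, with no approximation hypothesis. We also show that $A$ has Pełczyński's property (V) and is a Grothendieck space. The main tool is a noncommutative corona theorem with $\ell^1$-type data, proved by Rutsky's fixed point method.

## 1. Introduction

### Known results

Bourgain [B1, B2, B3] proved four theorems about bounded analytic functions.

1. $L^1/H^1$ has cotype 2.
2. Grothendieck's inequality holds for bilinear forms on the disc algebra and on $H^\infty$.
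3. Operators from the disc algebra into spaces of finite cotype extend to $C(\mathbb T)$, and reflexive subspaces of $L^1/H^1$ lift to $L^1$.
4. $H^\infty$ has property (V) and is a Grothendieck space.

For C\*-algebras, Grothendieck's inequality is due to Pisier under an approximation hypothesis, and to Haagerup in general. Its operator space form is due to Pisier–Shlyakhtenko and Haagerup–Musat. See [P] for these results. Property (V) for C\*-algebras is due to Pfitzner [Pf].

The problem of extending Bourgain's work to triangular operators and to Arveson's noncommutative $H^\infty$ dates from the 1980s; see [PX, §8]. The cotype question was posed in [Ra] and [PX, Problem 8.6], and was recently solved by Gao, Huang, Xu and Zhu [GHXZ].

In the finite tracial case, their proof also gives a K-closedness lemma and a Khintchine inequality for the quotient. From these one can deduce Theorem A below for Hilbert-space-valued operators on finite subdiagonal algebras. With Pisier's factorization theorem, one then gets Theorem B under an approximation hypothesis. I do not claim those special cases as new.

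Towards item 4, Ueda [U] proved that the predual of a finite subdiagonal algebra has property (V\*). This is weaker than property (V) for the algebra.

### New results

We prove the noncommutative forms of items 2, 3 and 4.

Let $M$ be a von Neumann algebra and $A$ a weak\*-closed unital subalgebra. Write $A^\sharp=\{a^*:a\in A\}$, and reserve $A^*$ for the dual space. The algebra $A$ is *subdiagonal* if $A+A^\sharp$ is weak\*-dense in $M$ and a faithful normal conditional expectation $\Phi$ onto $D=A\cap A^\sharp$ is multiplicative on $A$. It is *maximal* if no larger algebra is subdiagonal for $\Phi$. It is *finite* if $\Phi$ preserves a faithful normal tracial state. It is *semifinite* if $\Phi$ preserves a faithful normal trace that is semifinite on $D$.

Our results hold for a class of *admissible* pairs $A\subset M$, defined in §2. It contains:

- all semifinite subdiagonal algebras, such as $H^\infty\bar\otimes B(\ell^2)$;
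- all maximal subdiagonal algebras of σ-finite von Neumann algebras;
- all nest algebras in $B(H)$.

Below, $A\subset M$ and $B\subset N$ are admissible. For a state $\phi$, not necessarily normal, put $\|x\|_\phi=\phi(x^*x+xx^*)^{1/2}$.

**Theorem A.** Let $E$ have cotype $q\in[2,\infty)$ and let $u:A\to E$ be bounded.

(i) There is a state $\phi$ on $M$ with $\|ux\|\le C\|u\|\,\|x\|^{1-2/q}\|x\|_\phi^{2/q}$ for all $x\in A$.

(ii) $u$ extends to an operator $M\to E$ of norm at most $C\|u\|$.

Here $C$ depends only on $q$ and the cotype constant of $E$.

As far as I know, (ii) is new even for upper triangular matrices, with a constant independent of their size.

**Theorem B.** There is a universal constant $K$ with the following properties.

(i) For every bounded bilinear form $u$ on $A\times B$ there are states $\phi$ on $M$ and $\psi$ on $N$ with
$$|u(x,y)|\le K\|u\|\,\|x\|_\phi\|y\|_\psi .$$
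In particular, $u$ extends to a bounded form on $M\times N$.

(ii) If $u$ is jointly completely bounded, there are states $\phi_1,\phi_2$ on $M$ and $\psi_1,\psi_2$ on $N$ with
$$|u(x,y)|\le K\|u\|_{jcb}\big(\phi_1(xx^*)^{1/2}\psi_1(y^*y)^{1/2}+\phi_2(x^*x)^{1/2}\psi_2(yy^*)^{1/2}\big).$$

**Theorem C.** (i) $A$ has property (V): every unconditionally converging operator on $A$ is weakly compact. Hence $A$ is a Grothendieck space: weak\*-convergent sequences in $A^*$ converge weakly.

(ii) For every reflexive subspace $X\subset A^*$ there is a bounded linear map $X\to M^*$ sending each functional to an extension of it.

### Method

Rutsky [Ru], building on Kislyakov [Ki2], solves the corona problem with data in a sequence lattice as follows. Given a weight, he divides by an analytic function with that modulus and solves an easier Bézout equation. The solution determines a new weight, and the Fan–Kakutani theorem makes the two weights consistent.

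We follow this scheme, with fractional powers of accretive elements of $A$ in place of scalar outer functions.

**Theorem D.** For $p>4$ there are constants $\gamma_p\ge1$, with $\gamma_p\to1$ as $p\to\infty$, such that the following holds. Let $(\mu_j)$ be a finite family of positive numbers with sum 1. Let $c_j\in M$ be positive and invertible, with $\sum\mu_jc_j^p\le1$. Then there are $G_j\in A$ with
$$\sum\mu_jG_j=1,\qquad \max_j\|c_jG_j\|\le\gamma_p .$$

If $c_j=|a_j|$ with $a_j$ invertible in $A$, this solves $\sum(\mu_ja_j^{-1})g_j=1$ with $\max\|g_j\|\le\gamma_p$. So it is a corona theorem with $\ell^1$-type data and $\ell^\infty$ solutions.

Deriving Banach space properties from analytic cut-offs follows Bourgain and Kislyakov [B1, Ki1]. Our proofs do not use [GHXZ].

## 2. Conventions and quoted facts

A *random variable* is a function on a finite probability space $\Omega$ whose points have positive mass. For $M$-valued $Z$ put
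$$\|Z\|_\infty=\max_\omega\|Z(\omega)\|,\quad \|Z\|_c=\|\mathbb EZ^*Z\|^{1/2},\quad \|Z\|_r=\|Z^*\|_c,\quad [Z]=\max(\|Z\|_c,\|Z\|_r).$$
For fixed $\Omega$ these norms are equivalent. They satisfy
$$\|YZ\|_c\le\|Y\|_\infty\|Z\|_c,\qquad \|ZY\|_r\le\|Z\|_r\|Y\|_\infty,\qquad \|\mathbb EYZ\|\le\|Y\|_r\|Z\|_c .$$
Orthogonal projections of the scalar space $L^2(\Omega)$ act contractively for $[\,\cdot\,]$ (Bessel's inequality).

Let $A$ be finite subdiagonal, with trace $\tau$, and let $H^p$ be its closure in $L^p(M,\tau)$. We use the following facts; see also [PX, §8].

- **(F1)** Every positive invertible element of $M$ equals $kk^*$ with $k,k^{-1}\in A$. Also $H^2\cap M=A$ [Ar, Ex].
- **(F2)** If $k,k^{-1}\in A$, then $\tau\log|k|=\tau\log|\Phi(k)|$ [L].
- **(F3)** For $1<p<\infty$ there is a projection $P$ of $L^p$ onto $H^p$ whose norm is bounded in terms of $p$ [Ra].
- **(F4)** For $c\ge0$ and $p\ge2$, $\|cS\|_p^p\le\tau(c^p|S^*|^p)$. This is the Araki–Lieb–Thirring inequality [Ko].

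We use two theorems of Ky Fan [F]. The *Fan–Kakutani theorem* gives a fixed point for a set-valued self-map of a compact convex set in a locally convex space, provided the map has closed graph and nonempty convex values. The *minimax theorem* gives $\min_\xi\sup_d\Psi=\sup_d\min_\xi\Psi$ for a real function $\Psi(\xi,d)$ that is convex and lower semicontinuous in $\xi$ on a compact convex set, and affine in $d$ on a convex set.

### Admissible pairs

Call $A\subset M$ a *limit* of a net of pairs $A_i\subset M_i$ if there are unital completely positive maps $\alpha_i:M\to M_i$ and $\beta_i:M_i\to M$ such that:

- $\alpha_i(A)\subset A_i$;
- $\beta_i\alpha_i(x)\to x$ weak\* for every $x\in M$;
- for every bounded net $a_i\in A_i$, all weak\* cluster points of $\beta_i(a_i)$ lie in $A$.

The *admissible* pairs form the smallest class that contains the finite subdiagonal pairs and is closed under limits. This class is stable under $A\mapsto A^\sharp$ and $A\mapsto M_n(A)$, because both operations preserve finite pairs and limits. It contains the three families listed in §1, for the following reasons.

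*Semifinite algebras.* Take projections $e\uparrow1$ in $D$ of finite trace. Use the finite pairs $eAe\subset eMe$, with $\alpha(x)=exe$ and $\beta(y)=y+\tau(y)\tau(e)^{-1}(1-e)$.

*Nest algebras.* A nest algebra is the decreasing intersection of the algebras of its finite subnests, and these are semifinite subdiagonal. Take $\alpha_i=\beta_i=\mathrm{id}$.

*Maximal algebras in σ-finite $M$.* Haagerup's reduction for subdiagonal algebras ([X], with [JOS]) provides:

- a von Neumann algebra $\mathcal R\supset M$ with a normal conditional expectation $\mathcal E$ onto $M$;
- an algebra $\hat A\supset A$ in $\mathcal R$ with $\mathcal E(\hat A)=A$;
- conditional expectations $\mathcal E_n:\mathcal R\to\mathcal R_n$, tending pointwise weak\* to the identity, such that $\mathcal E_n(\hat A)=\hat A\cap\mathcal R_n$ is finite subdiagonal in $\mathcal R_n$.

Take $\alpha_n=\mathcal E_n|_M$ and $\beta_n=\mathcal E|_{\mathcal R_n}$.

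## 3. Analytic weights

In this section $A$ is finite subdiagonal.

**Lemma 1.** For every nonzero $v\in M_+$ there is $U\in A$ with $\operatorname{Re}U\ge v$ and $\|U\|_2\le2\|v\|_2$.

*Proof.* For small $\delta>0$, write $1-2\delta v=kk^*$ by (F1). Multiplying $k$ on the right by a unitary of $D$, we may assume $\Phi(k)\ge0$. Put $U=(1-k)/\delta$. Then
$$2\delta\operatorname{Re}U=(1-k)(1-k)^*+1-kk^*\ge2\delta v.$$
By (F2),
$$\tau(k)\ge1+\tau\log\Phi(k)=1+\tfrac12\tau\log(1-2\delta v)=1-\delta\tau(v)-\delta^2\tau(v^2)+O(\delta^3).$$
Hence $\delta^2\|U\|_2^2=2-2\delta\tau(v)-2\tau(k)\le2\delta^2\|v\|_2^2+O(\delta^3)$. Take $\delta$ small. ∎

Fix $p>4$ and put $\sigma=2/p$ and $\vartheta=\tan(\pi/p)<1$.

Suppose that $X\in M$ has positive invertible real part $R$. Then $X=R^{1/2}(1+ib)R^{1/2}$ with $b$ self-adjoint, so $\operatorname{Re}X^{-1}\le R^{-1}$. The spectrum of $X$ lies in a disc inside the right half-plane. Thus, if $X\in A$, all principal powers $X^z$ lie in $A$.

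Let $\Sigma$ be the convex cone of such $X$ with $\pm\operatorname{Im}X\le\vartheta R$, that is, with $\|b\|\le\vartheta$. The same formula shows that for $X\in\Sigma$,
$$X^{-1}\in\Sigma,\qquad (1+\vartheta^2)^{-1}R^{-1}\le\operatorname{Re}X^{-1}\le R^{-1},\qquad \|X\|_p\le(1+\vartheta^2)^{1/2}\|R\|_p. \tag{1}$$

**Lemma 2.** For every positive invertible $w\in M$ there is $V\in A\cap\Sigma$ such that
$$\|wV^{-1}\|,\ \|V^{-1}w\|\le(1-\vartheta)^{-1},\qquad \|V\|_p\le2^\sigma e^{2\sqrt\sigma}\|w\|_p,\qquad \|V^{iy}\|\le e^{\pi|y|/p}\quad(y\in\mathbb R).$$

*Proof.* Apply Lemma 1 to $v=w^{p/2}$ and put $V=U^\sigma=R+iJ$, with $R,J$ self-adjoint. For $0<a<1$ we have
$$U^a=\frac{\sin\pi a}{\pi}\int_0^\infty r^{a-1}\big(1-r(r+U)^{-1}\big)\,dr .$$
Since $\operatorname{Re}(r+U)^{-1}\le(r+v)^{-1}$, it follows that $\operatorname{Re}U^a\ge v^a$. Taking $a=\sigma$ and $a=2\sigma$ gives
$$R\ge w,\qquad R^2\ge R^2-J^2=\operatorname{Re}U^{2\sigma}\ge w^2 .$$

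Kato's inequality [Ka, Theorem 1.1] states that for accretive $U$ and $0\le\sigma<1/2$,
$$\|(\operatorname{Im}U^\sigma)\xi\|\le\tan(\pi\sigma/2)\,\|(\operatorname{Re}U^\sigma)\xi\| .$$
Thus $J^2\le\vartheta^2R^2$. It follows that $|J|\le\vartheta R$, so $V\in\Sigma$. The first two bounds follow from $\|wR^{-1}\|\le1$ and
$$V=(1+iJR^{-1})R=R(1+iR^{-1}J).$$

Von Neumann's inequality for the half-plane gives $\|U^{iy}\|\le e^{\pi|y|/2}$, which is the last bound. It also shows that, for $a>0$, the function $e^{az(z-1)}U^z|U|^{-z}$ has norm at most $e^{\pi^2/(16a)}$ on the lines $\operatorname{Re}z=0,1$. The three lines theorem with $a=\sigma^{-1/2}$ gives $\|U^\sigma|U|^{-\sigma}\|\le e^{2\sqrt\sigma}$. Therefore
$$\|V\|_p\le e^{2\sqrt\sigma}\|U\|_2^\sigma\le 2^\sigma e^{2\sqrt\sigma}\|w\|_p. \qquad∎$$

## 4. Proof of Theorem D

Regard $c=(c_j)$ as a random variable with $\mathbb Ec^p\le1$. Put
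$$\gamma=\gamma_p=(1-\vartheta)^{-1}(1+\vartheta^2)^{3/2}\,2^{\sigma+1/p}e^{2\sqrt\sigma}.$$
This tends to 1 as $p\to\infty$.

First let $A$ be finite subdiagonal. Fix $0<\delta<1$ and consider the weak\*-compact convex set
$$\mathcal G=\{G:\Omega\to A\ :\ \|G\|_\infty\le\gamma\delta^{-2},\ \|1-\mathbb EG\|_p\le\gamma\delta\}.$$
A *test function* is an $M$-valued $f$ with $\mathbb E\|f\|_1\le1$. Put $\Lambda(G,f)=\operatorname{Re}\mathbb E\,\tau(cGf)$.

**Step 1: solving the equation for one weight.** Given a test function $f$, let $w=(|f^*|+\delta)^{1/p}$. With $p'$ the conjugate exponent,
$$\mathbb E\|w\|_p^p\le2,\qquad \mathbb E\|w^{-1}f\|_{p'}^{p'}\le1 .$$
Apply Lemma 2 at each point of $\Omega$ to get $V$, with real part $R$. Define
$$S=(\delta+\mathbb EV^{-1})^{-1}\in A\cap\Sigma,\qquad G=SV^{-1}.$$
By (1) and operator convexity of the inverse,
$$\operatorname{Re}S\le(1+\vartheta^2)(\mathbb ER^{-1})^{-1}\le(1+\vartheta^2)\,\mathbb ER .$$
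So $\|S\|_p\le(1+\vartheta^2)^{3/2}\,\mathbb E\|V\|_p\le(1-\vartheta)\gamma$.

We have $\|S\|\le\delta^{-1}$, $\|w^{-1}\|\le\delta^{-1}$ and $1-\mathbb EG=\delta S$. Hence $G\in\mathcal G$. Since $S$ is not random, (F4) gives $\mathbb E\|cS\|_p^p\le\|S\|_p^p$. Hölder's inequality, applied to $cGf=(cS)(V^{-1}w)(w^{-1}f)$, now gives $\Lambda(G,f)\le\gamma$.

**Step 2: making the weight consistent with the solution.** Let $\mathcal F$ be the convex hull of finitely many test functions. On $\mathcal G\times\mathcal F$ consider the map
$$(G,f)\mapsto\{G'\in\mathcal G:\Lambda(G',f)\le\gamma\}\times\{f'\in\mathcal F:\Lambda(G,f')=\max_{\mathcal F}\Lambda(G,\cdot)\}.$$
Its values are convex, and they are nonempty by Step 1. Its graph is closed because $\Lambda$ is jointly continuous on $\mathcal G\times\mathcal F$. At a fixed point $(G,f)$ we have
$$\max_{\mathcal F}\Lambda(G,\cdot)=\Lambda(G,f)\le\gamma .$$
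By compactness, one $G_\delta\in\mathcal G$ satisfies $\Lambda(G_\delta,f)\le\gamma$ for all test functions. This means $\|cG_\delta\|_\infty\le\gamma$.

Since $c$ is invertible, the $G_\delta$ are uniformly bounded. A weak\* cluster point as $\delta\to0$ satisfies $\mathbb EG=1$ and $\|cG\|_\infty\le\gamma$.

**Step 3: limits.** Suppose that $A\subset M$ is a limit of pairs for which the theorem holds. Apply the theorem to $c_i=\alpha_i(c^p)^{1/p}$ to get $G_i$. Operator convexity of $x^{-2/p}$ gives
$$G_iG_i^*\le\gamma^2c_i^{-2}\le\gamma^2\alpha_i(c^{-2}).$$
By the Schwarz inequality, $\beta_i(G_i)\beta_i(G_i)^*\le\gamma^2\beta_i\alpha_i(c^{-2})$. A weak\* cluster point $G$ of $\beta_i(G_i)$ is $A$-valued and satisfies $\mathbb EG=1$ and $GG^*\le\gamma^2c^{-2}$. ∎

## 5. Cut-offs

From now on $A\subset M$ is any admissible pair. Put $\kappa_p=3^{1/p}\gamma_p$, so that $\kappa_p\to1$.

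**Lemma 3 (cut-off).** Let $p>4$ and $0<\delta\le1$. Let $b$ be $M_+$-valued with $\|\mathbb Eb\|\le\delta^2$. There is an $A$-valued $g$ with
$$\mathbb Eg=1,\qquad \|(1+b)^{1/p}g\|_\infty\le\kappa_p,\qquad [g-1]\le\kappa_p\delta .$$
The same holds with $g(1+b)^{1/p}$ in place of $(1+b)^{1/p}g$.

*Proof.* Let $n=\lceil\delta^{-2}\rceil$. On $\Omega^n$ put $c=(1+\sum_jb(\omega_j))^{1/p}$, so that $\mathbb Ec^p\le3$. Theorem D gives an $A$-valued $G$ with $\mathbb EG=1$ and $\|cG\|_\infty\le\kappa_p$. Averaging over permutations, we may take $G$ symmetric.

Put $g=\mathbb E(G\mid\omega_1)$. The norm bound follows from $(1+b(\omega_1))^{2/p}\le c^2$. The sum $\sum_j(g(\omega_j)-1)$ is an orthogonal projection of $G$, and its terms are independent and centred. Hence $n[g-1]^2\le[G]^2\le\kappa_p^2$.

For the last assertion, apply this to $A^\sharp$ and take adjoints. ∎

**Lemma 4 (absorption).** For every $\eta>0$ there is $K_\eta\ge1$ with the following property. Let $Z$ be $A$-valued, with $\|Z\|_\infty\le1$ and $K_\eta[Z]^2\le1$. Then there are $A$-valued $g,g'$ with $\|g\|_\infty^2,\|g'\|_\infty^2\le1+\eta$ such that the operators $T_\omega x=g'(\omega)xg(\omega)$ on $A$ satisfy
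$$\|T_\omega x+\lambda Z(\omega)\|\le(1+\eta)\max(\|x\|,|\lambda|)\qquad(x\in A,\ \lambda\in\mathbb C), \tag{2}$$
$$\|\mathbb ET_\omega-\mathrm{id}\|\le K_\eta[Z]^2. \tag{3}$$

*Proof.* We may assume $Z\neq0$. Choose $p$ with $\kappa_p^2\le1+\eta/2$. Then choose $L\ge1$ such that
$$\kappa_p^2(1+Lr^2)^{-2/p}+r\le1+\eta\qquad(0\le r\le1).$$
Put $K_\eta=\kappa_p^2L$. Apply the second form of Lemma 3 to $LZ^*Z$ to get $g$, and the first form to $LZZ^*$ to get $g'$. Then
$$g^*g+|Z|\le1+\eta,\qquad g'g'^*+|Z^*|\le1+\eta .$$
Let $Z=v|Z|$ be the polar decomposition. Then (2) follows from
$$g'xg+\lambda Z=\begin{pmatrix}g'&v|Z|^{1/2}\end{pmatrix}\begin{pmatrix}x&0\\0&\lambda\end{pmatrix}\begin{pmatrix}g\\|Z|^{1/2}\end{pmatrix}.$$
Since $\mathbb Eg=\mathbb Eg'=1$, we have $\mathbb ET_\omega x-x=\mathbb E(g'-1)x(g-1)$. This gives (3). ∎

Write $|X|_s\le C$ if for every integer $k\ge0$ there are $M$-valued $Y_k,Y_k'$ with
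$$\|Y_k\|_\infty,\ \|Y'_k\|_\infty\le C2^k,\qquad \|X-Y_k\|_c,\ \|X-Y'_k\|_r\le C2^{-sk}.$$

**Lemma 5 (truncation).** Let $t\ge1$, and let $X$ be $A$-valued with $|X|_{4t+3}\le1$. For every integer $n\ge0$ there is an $A$-valued $X_n$ with
$$\|X_n\|_\infty\le C2^n,\qquad [X-X_n]\le C2^{-tn},$$
where $C$ is absolute.

*Proof.* Put $D_k=Y_{k+1}-Y_k$. Then $\|D_k\|_\infty\le3\cdot2^k$ and $\|D_k\|_c\le2\cdot2^{-(4t+3)k}$. Using $|D_k|^6\le\|D_k\|_\infty^4|D_k|^2$, we find that
$$b=\sum_{k\ge n}(2^{tk}|D_k|/3)^6\quad\text{satisfies}\quad\|\mathbb Eb\|\le4^{-(t+1)n}.$$
Take $g$ from Lemma 3 with $p=6$, and write $\kappa=\kappa_6$. Operator monotonicity gives $(2^{tk}|D_k|/3)^2\le(1+b)^{1/3}$ for $k\ge n$. So $\|D_kg\|_\infty\le3\kappa2^{-tk}$, and summing gives $\|(X-Y_n)g\|_\infty\le6\kappa2^{-tn}$.

It follows that $\|Xg\|_\infty\le7\kappa2^n$ and
$$\|X(1-g)\|_c\le\|Y_n\|_\infty[1-g]+\|X-Y_n\|_c+\|(X-Y_n)g\|_\infty\le8\kappa2^{-tn}.$$
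Symmetrically, there is an $A$-valued $g'$ with $\|g'\|_\infty\le\kappa$, $\|g'X\|_\infty\le7\kappa2^n$ and $\|(1-g')X\|_r\le8\kappa2^{-tn}$.

Put $X_n=Xg+g'X-g'Xg$. Then $X-X_n=(1-g')X(1-g)$, and both bounds follow. ∎

The next lemma is a standard moment estimate of Khintchine–Rosenthal type.

**Lemma 6.** Let $X=\sum_jZ_j(\omega_j)$ be a sum of independent centred $M$-valued variables, with $\|Z_j\|_\infty\le1$ and $[X]\le1$. Then $|X|_s\le C_s$ for every $s>0$.

*Proof.* Let $M\subset B(H)$, and let $X$ act on $L^2(\prod\Omega_j;H)$. Let $P_j$ be averaging over $\omega_j$, and put $Q_j=1-P_j$. Let $\mathcal H_k$ be the span of the functions of at most $k$ coordinates. On $\mathcal H_k$ we have $\sum_j\|Q_j\xi\|^2\le k\|\xi\|^2$.

For every $\xi$,
$$\sum_j\|Z_jP_j\xi\|^2\le\sum_j\langle(\mathbb EZ_j^*Z_j)\xi,\xi\rangle\le\|\xi\|^2,$$
and the same holds for $Z_j^*$. Since $P_jZ_jP_j=0$, unit vectors $\xi,\zeta\in\mathcal H_k$ satisfy
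$$|\langle X\xi,\zeta\rangle|\le\sum_j\big(|\langle Z_jP_j\xi,Q_j\zeta\rangle|+|\langle Q_j\xi,Z_j^*P_j\zeta\rangle|+|\langle Z_jQ_j\xi,Q_j\zeta\rangle|\big)\le2\sqrt k+k .$$
Thus $X$ and $X^*$ map $\mathcal H_{k-1}$ into $\mathcal H_k$ with norm at most $3k$. Applying them alternately to constant vectors gives
$$\|\mathbb E|X|^{2m}\|,\ \|\mathbb E|X^*|^{2m}\|\le(3^mm!)^2 .$$
Now take an integer $m\ge s+1$ and put $Y_k=Y_k'=X1_{[0,2^k]}(|X|)$. ∎

## 6. Property (V): proof of Theorem C(i)

For an operator $u:A\to E$ define
$$\nu(u)=\inf_{\phi,\ \delta>0}\ \sup\{\|ux\|:\|x\|\le1,\ \|x\|_\phi\le\delta\}.$$
This is a seminorm, as one sees by averaging states. Clearly $\nu(u)\le\|u\|$.

Suppose that $\nu(u)=0$. For every $\varepsilon>0$ there are $\phi$ and $C_\varepsilon$ with
$$\|ux\|\le\varepsilon\|x\|+C_\varepsilon\|x\|_\phi. \tag{4}$$
By Hahn–Banach, the image under $u^*$ of the unit ball lies within $\varepsilon$ of a bounded linear image of a Hilbert ball. As $\varepsilon$ is arbitrary, $u^*$ is weakly compact, and hence so is $u$.

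It remains to show that if $\nu(u)>r>0$, then $u$ is not unconditionally converging.

*Claim.* If $\nu(u)>r$ and $\eta>0$, there are $z\in A$ and an operator $T$ on $A$ such that
$$\|uz\|>r,\qquad \nu(uT)>r,\qquad \|Tx+\lambda z\|\le(1+\eta)\max(\|x\|,|\lambda|).$$

Every state has infimum 0 on the set
$$\{x^*x+xx^*:x\in A,\ \|x\|\le1,\ \|ux\|>r\}.$$
By Hahn–Banach, 0 lies in the norm-closed convex hull of this set. So there are $A$-valued $Z$ with $\|Z\|_\infty\le1$, with $\|uZ(\omega)\|>r$ for all $\omega$, and with $[Z]$ arbitrarily small. Lemma 4 gives
$$\nu(u)\le\mathbb E\,\nu(uT_\omega)+\|u\|K_\eta[Z]^2 .$$
If $[Z]$ is small enough, then $\nu(uT_\omega)>r$ for some $\omega$. Take $z=Z(\omega)$ and $T=T_\omega$. This proves the claim.

Apply the claim successively to $u,\ uT_1,\ uT_1T_2,\dots$, with $\eta=2^{-k}$ at step $k$, obtaining $z_k$ and $T_k$. Put $y_k=T_1\cdots T_{k-1}z_k$. Then $\|uy_k\|>r$ for all $k$, while
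$$\Big\|\sum_{k\le n}\lambda_ky_k\Big\|=\|\lambda_1z_1+T_1(\lambda_2z_2+T_2(\cdots))\|\le e\max_k|\lambda_k| .$$
So $\sum y_k$ is weakly unconditionally Cauchy, and $\sum uy_k$ diverges. This proves property (V).

Finally, $A$ is a dual space. If an operator $A\to c_0$ were not weakly compact, it would fix a copy of $c_0$, by (V). That copy would be complemented in $A$ by Sobczyk's theorem, which is impossible in a dual space. So $A$ is a Grothendieck space. ∎

## 7. Finite cotype and Grothendieck's inequalities

Let $E$ satisfy $\sum\|y_j\|^q\le C_E^q\,\mathbb E\|\sum\epsilon_jy_j\|^q$, where the $\epsilon_j$ are independent signs. Let $u:A\to E$ have norm at most 1. Write $\|uZ\|_q=(\mathbb E\|uZ\|^q)^{1/q}$. Constants in this section may depend on $q$ and $C_E$.

**Proposition 7.** If $X$ is $A$-valued and $|X|_{4q+3}\le1$, then $\|uX\|_q\le C$.

*Proof.* We first show that every $A$-valued $Z$ satisfies
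$$\|uZ\|_q\le C\|Z\|_\infty^{1-1/q}[Z]^{1/q}. \tag{5}$$
Let $\rho(\delta)\le1$ be the supremum of $\|uZ\|_q$ over all $\Omega$ and all $A$-valued $Z$ with $\|Z\|_\infty\le1$ and $[Z]\le\delta$. Fix an integer $n\ge(4C_E)^{2q}$, and fix $\eta>0$ with $(1+\eta)^n\le2$.

Take such a $Z$, assume $K_\eta\delta^2\le1$, and apply Lemma 4. On $\Omega^n\times\{\pm1\}^n$ define
$$W_0=0,\qquad W_j=T_{\omega_j}W_{j-1}+\epsilon_jZ(\omega_j).$$
By (2), $\|W_n\|_\infty\le2$. The variables $W_{j-1}$, $\omega_j$ and $\epsilon_j$ are independent, so
$$[W_j]^2\le(1+\eta)^2[W_{j-1}]^2+\delta^2 .$$
Therefore $[W_n]\le2\sqrt n\,\delta$, and $\|uW_n\|_q\le2\rho(\sqrt n\,\delta)$.

We have $W_n=\sum_j\epsilon_jZ_j'$, where $Z_j'=T_{\omega_n}\cdots T_{\omega_{j+1}}Z(\omega_j)$. Moreover,
$$\mathbb E(Z_j'\mid\omega_j)=(\mathbb ET_\omega)^{n-j}Z(\omega_j).$$
Jensen's inequality and (3) give $\|uZ'_j\|_q\ge\|uZ\|_q-2nK_\eta\delta^2$. The cotype inequality now yields
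$$\rho(\delta)\le2C_En^{-1/q}\rho(\sqrt n\,\delta)+2nK_\eta\delta^2 .$$
This inequality is trivial when $K_\eta\delta^2>1$, so it holds for all $\delta$.

Put $h(\delta)=\delta^{-1/q}\rho(\delta)$. Then $h\le1$ on $[1,\infty)$, and $h(\delta)\le\frac12h(\sqrt n\,\delta)+2nK_\eta$ on $(0,1]$. So $h\le4nK_\eta$, which proves (5).

Now take the $X_k$ of Lemma 5 with $t=q$. By (5), $\|u(X_{k+1}-X_k)\|_q\le C2^{-k/q}$. Since $X_k\to X$ and $\|X_0\|_\infty\le C$, summing over $k$ finishes the proof. ∎

**Proof of Theorem A(i).** Let $Z\ne0$ be $A$-valued with $\|Z\|_\infty\le1$. Put $n=\lfloor[Z]^{-2}\rfloor$ and $X=\sum_{j\le n}\epsilon_jZ(\omega_j)$. By cotype, Lemma 6 and Proposition 7, we have $n\,\mathbb E\|uZ\|^q\le C$. Hence
$$\mathbb E\|uZ\|^q\le2C[Z]^2\le2C\max_\phi\mathbb E\|Z\|_\phi^2 .$$
Apply the minimax theorem to the state space of $M$ and the finitely supported probability measures on the unit ball of $A$. It gives one state $\phi$ with $\|ux\|^q\le2C\|x\|_\phi^2$ whenever $\|x\|\le1$. Homogeneity gives (i). ∎

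**Proof of Theorem B(i).** We first check that $A^*$ has cotype 2 with a universal constant. For $f_1,\dots,f_n\in A^*$ put
$$\Gamma=\sup\Big\{\Big|\sum f_j(x_j)\Big|:x_j\in A,\ \Big[\sum\epsilon_jx_j\Big]\le1\Big\}<\infty .$$
Since $[\sum\epsilon_jx_j]^2\le\sum\|x_j\|^2$, we have $\Gamma\ge(\sum\|f_j\|^2)^{1/2}$.

By Lemmas 5 and 6, each sum $\sum\epsilon_jx_j$ in the definition of $\Gamma$ equals $Y+Z$, where $Y,Z$ are $A$-valued, $\|Y\|_\infty\le C$ and $[Z]\le1/2$. Then
$$\sum f_j(x_j)=\mathbb E\Big(\sum\epsilon_jf_j\Big)(Y)+\sum f_j(\mathbb E\epsilon_jZ).$$
Bessel's inequality gives $\Gamma\le C\,\mathbb E\|\sum\epsilon_jf_j\|+\Gamma/2$. So $A^*$ has cotype 2, and likewise $B^*$.

Now view the form $u$ as an operator $A\to B^*$. By Theorem A(i), $\|ux\|\le C\|u\|\|x\|_\phi$ for some $\phi$. Thus $u=vj$, where $j:A\to H_\phi$ is the canonical map into the Hilbert space defined by $\|\cdot\|_\phi$, and $\|v\|\le C\|u\|$.

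Theorem A(i), applied to $v^*|_B:B\to H_\phi^*$, gives a state $\psi$ with $\|v^*y\|\le C\|v\|\|y\|_\psi$. This proves the inequality. The form extends to $M\times N$ by orthogonal projection in the two Hilbert spaces. ∎

**Proof of Theorem B(ii).** We use the embezzlement argument of Regev and Vidick [RV]. Let $\|u\|_{jcb}\le1$. Put
$$h_n=\sum_{a\le n}1/a,\qquad \xi=\sum_{a\le n}(ah_n)^{-1/2}e_a\otimes e_a .$$
The form $u_n(x\otimes\alpha,y\otimes\beta)=u(x,y)\langle(\alpha\otimes\beta)\xi,\xi\rangle$ has norm at most 1 on $M_n(A)\times M_n(B)$.

Take finitely many $x_i\in A$, $y_i\in B$ and $t_i>0$. For $a,b\le n$, let $L_{iab}$ be the length of $(a-1,a]\cap(t_i^2(b-1),t_i^2b]$. Then $\sum_bL_{iab}\le1$ and $\sum_aL_{iab}\le t_i^2$. Also, as $n\to\infty$,
$$\frac1{t_ih_n}\sum_{a,b}\frac{L_{iab}}{\sqrt{ab}}=\frac1{t_ih_n}\int_0^{n\min(1,t_i^2)}\frac{dr}{\sqrt{\lceil r\rceil\lceil r/t_i^2\rceil}}\longrightarrow1 .$$
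Apply (i) to $u_n$ and the pairs $\big(\sqrt{L_{iab}}\,x_i\otimes e_{ab},\ t_i^{-1}\sqrt{L_{iab}}\,y_i\otimes e_{ab}\big)$. Summing over $i,a,b$ and letting $n\to\infty$ gives
$$\sum|u(x_i,y_i)|\le\frac K2\Big(\Big\|\sum x_ix_i^*\Big\|+\Big\|\sum t_i^2x_i^*x_i\Big\|+\Big\|\sum y_i^*y_i\Big\|+\Big\|\sum t_i^{-2}y_iy_i^*\Big\|\Big).$$
The minimax theorem gives four states such that, for all $x,y$ and $t>0$,
$$|u(x,y)|\le\tfrac K2\big(\phi_1(xx^*)+t^2\phi_2(x^*x)+\psi_1(y^*y)+t^{-2}\psi_2(yy^*)\big).$$
Replace $(x,y)$ by $(rx,y/r)$ and optimize over $r$ and $rt$. ∎

## 8. The extension theorem

We need a Riesz projection that is bounded for a left weight and a right weight at once. As in §4, we first solve the problem for each weight. We then remove the dependence on the weight, this time by the minimax theorem.

**Proposition 8.** Let $s\ge1$, and let $m$ be $M$-valued with $\|m\|_\infty\le1$. There is an $A$-valued $X$ with $|X|_s\le C_s$ such that
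$$\mathbb E(aX)=\mathbb E(am)\quad\text{for every scalar random variable $a$ with }\mathbb E(am)\in A. \tag{6}$$

*Proof.* The statement passes to limits. Indeed, solve the problem for $\alpha_i(m)$, apply $\beta_i$ to the resulting $X,Y_k,Y_k'$, and take weak\* limits along a cofinal ultrafilter. These variables are bounded in $i$ because $\Omega$ is fixed. The norms involved are weak\* lower semicontinuous, and $\beta_i$ does not increase them.

So assume that $A$ is finite subdiagonal. Put $p=2s+4$ and
$$\mathcal D=\{d\in M:d\ge\tfrac12,\ \tau(d)=1\}.$$
Constants below depend only on $s$.

**Step 1: a two-sided projection.** Fix $d\in\mathcal D$. Let $V$ be given by Lemma 2 for $w=d^{1/p}$. Define $\mathcal Lx=Vx+xV$ on $L^p$. Its inverse is $x\mapsto\int_0^\infty e^{-rV}xe^{-rV}dr$, and both maps preserve $H^p$. We have the Dore–Venni estimate [DV]
$$\|Vx\|_p+\|xV\|_p\le C\|\mathcal Lx\|_p. \tag{7}$$

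To see that the constant is uniform, apply the holomorphic functional calculus to the operator $x\mapsto(\log V)x-x\log V$. This gives
$$V\mathcal L^{-1}x=\frac x2+\frac1{2i}\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{V^{iy}xV^{-iy}}{\sinh\pi y}\,dy .$$
The numerator has norm at most $e^{2\pi|y|/p}\|x\|_p$. So only the term $x'=\mathrm{p.v.}\int_{-1}^1V^{iy}xV^{-iy}\,dy/y$ needs an estimate. For $|r|\le1$, the element $V^{ir}x'V^{-ir}$ is the value at $r$ of a truncated Hilbert transform of $1_{[-2,2]}(y)V^{iy}xV^{-iy}$. The UMD constant of $L^p(M)$ is bounded in terms of $p$ [PX], so $\|x'\|_p\le C\|x\|_p$. This proves (7).

Put $X=\mathcal L^{-1}P\mathcal Lm$, with $P$ from (F3). The operator $\mathcal L^{-1}P\mathcal L$ fixes $A$, so $X$ is $H^p$-valued and satisfies (6). By (7) and Lemma 2, at every point of $\Omega$,
$$\|Xw\|_p,\ \|wX\|_p\le C_1 .$$

**Step 2: splitting.** Suppose that $\|xw\|_p\le1$, with polar decomposition $xw=vb$, and let $\lambda\ge1$. On the strip $0\le\operatorname{Re}z\le1$ consider the bounded $L^2$-valued analytic function
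$$F(z)=\lambda^{1-pz/2}\,v\,b^{pz/2}d^{-z/2}.$$
It satisfies $F(2/p)=x$, $\|F(iy)\|\le\lambda$ and $\|F(1+iy)d^{1/2}\|_2\le\lambda^{-s-1}$. The Poisson formula at $2/p$ therefore writes $x=x_0+x_1$, with $\|x_0\|\le\lambda$ and $\|x_1d^{1/2}\|_2\le\lambda^{-s-1}$.

Apply this to $X/C_1$ and $X^*/C_1$, with $\lambda=2^k$. We get $Y_k,Y'_k$ bounded by $C_1 2^k$ such that $\xi=(X,(Y_k),(Y'_k))$ satisfies
$$\Psi(\xi,d):=\sum_{k\ge0}4^{sk}\,\mathbb E\big(\|(X-Y_k)d^{1/2}\|_2^2+\|d^{1/2}(X-Y'_k)\|_2^2\big)\le C_2 .$$

**Step 3: all weights at once.** Let $\mathcal K$ be the set of all $\xi=(X,(Y_k),(Y'_k))$ such that:

- $X$ is $H^2$-valued and satisfies (6);
- $\|Y_k\|_\infty,\|Y'_k\|_\infty\le C_1 2^k$ for all $k$;
- $\Psi(\xi,1)\le2C_2$.

This set is convex, and it is compact in the product of the weak $L^2$ topologies. It contains the tuples from Step 2, because $d\ge\frac12$. On $\mathcal K\times\mathcal D$, the function $\Psi$ is finite, convex and lower semicontinuous in $\xi$, and affine in $d$.

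The minimax theorem gives one $\xi\in\mathcal K$ with $\Psi(\xi,d)\le C_2$ for all $d\in\mathcal D$. Take $d=(1+d_0)/2$, where $d_0\in M_+$ is arbitrary with $\tau(d_0)=1$. This yields
$$\mathbb E|X-Y_k|^2\le2C_2\,4^{-sk},\qquad \mathbb E|(X-Y'_k)^*|^2\le2C_2\,4^{-sk}.$$
In particular $X$ is bounded, so it is $A$-valued by (F1), and $|X|_s\le C_s$. ∎

**Proof of Theorem A(ii).** Let $\mathbf t\in A\otimes E^*$ have projective norm less than 1 in $M\otimes E^*$. Write $\mathbf t=\mathbb E(m\otimes f)$, where $m$ and $f$ take values in the unit balls of $M$ and $E^*$.

Take $X$ from Proposition 8 with $s=4q+3$. For each $y\in E$ we have $\mathbb E(f(y)m)\in A$. So (6) gives $\mathbf t=\mathbb E(X\otimes f)$. By Proposition 7,
$$|\langle u,\mathbf t\rangle|=|\mathbb Ef(uX)|\le C\|u\| .$$
Hahn–Banach now gives an extension $M\to E^{**}$ of norm at most $C\|u\|$.

To obtain values in $E$, we may assume $q>2$. Let $\phi$ be given by (i), and let $j:A\to H_\phi$ be the canonical map. Give $A_\phi=j(A)\subset H_\phi$ the quotient norm. By (i), $u$ factors through the real interpolation space $(A_\phi,H_\phi)_{2/q,1}$.

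This space contains the complex interpolation space $E_1=[A_\phi,H_\phi]_{1/q}$ continuously. Since $H_\phi$ is a Hilbert space, $E_1$ is uniformly convex, with a modulus controlled by $q$ [CR]. Hence $E_1$ is reflexive and has finite cotype, with constants controlled by $q$. Extend $j:A\to E_1$ to a map $M\to E_1^{**}=E_1$ by the first part of the proof, and compose with the map $E_1\to E$. ∎

**Proof of Theorem C(ii).** Define $u:A\to X^*$ by $(ua)(f)=f(a)$. Its adjoint is the inclusion $X\subset A^*$, so $u$ is a quotient map. It is weakly compact, hence unconditionally converging. By §6, $\nu(u)=0$, so (4) holds with $\varepsilon=1/8$.

Suppose that $X^*$ has no finite cotype. By the Maurey–Pisier theorem, for each $n$ its unit ball contains $y_1,\dots,y_n$ with $\|\sum\pm y_j\|\ge n/2$ for all signs. Lift these vectors to $x_j\in A$ with $\|x_j\|\le2$. Averaging (4) over the sums $\sum\pm x_j$ gives
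$$n/2\le n/4+C_{1/8}\sqrt{8n},$$
which is false for large $n$.

So $X^*$ has finite cotype, and Theorem A(ii) extends $u$ to $\tilde u:M\to X^*$. The adjoint $\tilde u^*:X\to M^*$ is the required map. ∎
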